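# There is no closed maximal cofinitary group

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that no maximal cofinitary group is closed, or even $G_\delta$, so $F_\sigma$ is the least possible complexity of such a group. We also show that every closed cofinitary group extends to a Borel maximal one, that some $F_\sigma$ cofinitary group does not, and that maximal cofinitary groups occur at every higher Borel level.

## Introduction

Maximal cofinitary groups (mcgs) are usually obtained from Zorn's lemma, and one would like to know how simple they can be. For their relatives, the infinite mad families, Mathias [Ma] showed that no analytic example exists. For mcgs, the main restrictions are due to Kastermans:

**Theorem ([Ka2], [Ka3]):** An mcg is not contained in a $K_\sigma$ set, and it has finitely many orbits.

In the other direction, Horowitz and Shelah proved:

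**Theorem ([HwSh]):** $ZF$ proves that there is a Borel mcg.

Schrittesser [Sc] made the group arithmetical, and the best known bound is that of Mejak and Schrittesser:

**Theorem ([MS]):** There is a $\Pi^0_1$ set which freely generates a $\Sigma^0_2$ mcg.

Since $G_\delta$ subgroups of $S_\infty$ are closed, this leaves the question of whether there is a closed mcg. It is asked in [Ka1] and again in [To] and [Sc], and a positive answer is stated as an aim in [HwSh]. It is observed in [MS] that a closed mcg cannot be a free product, while Schembecker [Sm] found $F_\sigma$ mcgs which are not free products.

We show that the answer is negative. The reason is that every mcg is oligomorphic, which answers another question from [Ka1]. We then strengthen the existence theorem, by extending a prescribed group to a Borel mcg. This determines the Borel classes of mcgs. Finally, we show that the hypothesis on the prescribed group cannot be dropped.

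The negative result generalizes Kastermans' theorems. The positive results follow the strategy of [HwSh]: start from a free family of permutations, alter them on almost disjoint sets, and count inside large finite blocks. We use the terms "surgery" and "site" from [Sc], and, as in [MS], the generators code the witnesses for their own surgery. Claim 9 is a uniform version of Mathias' theorem; compare the tree argument of [To]. We work in $ZFC$ and with boldface classes.

## The main theorem

**Definition 1:** Let $G$ be a subgroup of $S_\infty$.

a. $G$ is *cofinitary* if every $g\in G\setminus\{1\}$ has finitely many fixed points. Equivalently, elements of $G$ which agree on an infinite set are equal. An *mcg* is a cofinitary group which is not properly contained in another one.

b. $G$ is *oligomorphic* if it has finitely many orbits on $\omega^k$ for every $k$.

c. $G$ is *narrow* if there are $y_0<y_1<\cdots$ such that every $g\in G$ satisfies $g(y_s)>y_{s-1}$ for almost all $s$.

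Convention: "Almost all" means all but finitely many. Borel classes are computed in $\omega^\omega$. A group is *closed* if it is closed in $S_\infty$, which includes the groups closed in $\omega^\omega$. We write $F$ for the free group of rank $2^{\aleph_0}$.

**Theorem 2:**

A. Every subgroup of countable index in an mcg is oligomorphic. No mcg is closed, and no mcg is $G_\delta$.

B. Let $G$ be a narrow Borel cofinitary group. For example, $G$ may be any Borel cofinitary group which is closed, or contained in a $K_\sigma$ set, or not oligomorphic. Then $G$ is contained in a Borel mcg $M\cong G*F$. If $G$ is $F_\sigma$, then $M$ can be taken to be $F_\sigma$.

C. Let $1\le\alpha<\omega_1$. There is a $\mathbf\Sigma^0_\alpha$-complete mcg iff $\alpha\ge2$, and there is a $\mathbf\Pi^0_\alpha$-complete mcg iff $\alpha\ge3$.

D. There is an $F_\sigma$ cofinitary group which is contained in no Borel mcg.

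Part A needs only items 3–5 below.

**Claim 3:** a. If $G\le S_\infty$ has a non-oligomorphic subgroup of countable index, or is contained in a $K_\sigma$ set, then $G$ is narrow.

b. A closed cofinitary group is not oligomorphic.

**Proof:** a. Let $H\le G$ be non-oligomorphic and of countable index. Take the least $k$ such that $H$ has infinitely many orbits on $\omega^{k+1}$. Then the stabilizer $H'\le H$ of some $k$-tuple has infinitely many orbits on $\omega$. It has countable index in $G$, so write $G=\bigcup_iH'h_i$. Choose $y_s>y_{s-1}$ outside the finitely many $H'$-orbits of the points $h_i(z)$ with $i\le s$ and $z\le y_{s-1}$. If $g^{-1}\in H'h_i$ and $s>i$, then $y_s\ne g^{-1}(z)$ for all $z\le y_{s-1}$. That is, $g(y_s)>y_{s-1}$.

If $G$ is covered by compact sets $Q_i$, choose $y_s$ above $y_{s-1}$ and above all $h(z)$ with $h\in Q_i$, $i\le s$ and $z\le y_{s-1}$, and argue in the same way.

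b. This is a standard piece of model theory (see [Ho]). A closed oligomorphic group is $\operatorname{Aut}(\mathcal A)$ for an $\aleph_0$-categorical structure $\mathcal A$ on $\omega$ in a countable language. By the Ehrenfeucht–Mostowski theorem, $\operatorname{Th}(\mathcal A)$ has a countable model containing a copy of $\mathbb Q$, every order automorphism of which extends to an automorphism of the model. This model is isomorphic to $\mathcal A$, and $(\mathbb Q,<)$ has a nontrivial automorphism with infinitely many fixed points. $\square$

**Definition 4:** Fix $Y=\{y_0<y_1<\cdots\}\subseteq\omega$, and let $S=\{y_s:s\text{ is odd}\}$.

a. Let $C_n$ consist of the identity and all $g\in S_\infty$ such that $g(y_s)\ne y_s$ and $g^{\pm1}(y_s)>y_{s-1}$ for every $s>n$. Both $C_n$ and $C_n\setminus\{1\}$ are closed in $S_\infty$. For $g\in C_n$ and $s>n$ we have

$$g^{\pm1}(y_s)>y_{s-1},\qquad\text{and}\qquad g^{\pm1}(y_s)\notin Y\text{ unless }g=1.\tag{$*$}$$

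Indeed, $g(y_s)=y_r$ with $r>s$ would give $g^{-1}(y_r)\le y_{r-1}$, and similarly for $g^{-1}$. We say that $Y$ is *adapted* to $G$ if $G\subseteq\bigcup_nC_n$. Every narrow cofinitary group has an adapted $Y$.

b. Fix an injection $t\mapsto s(t)$ from the nonempty members of $\omega^{<\omega}$ to the positive even numbers, with $s(t)<s(t')$ whenever $t\subsetneq t'$. By induction on $|t|$ we define an ordered pair $E_t$, called an *edge*. Let $p$ be the set of edges of the proper initial segments of $t$.

- If $|t|$ is odd, let $E_t=(z,y_{s(t)})$, where $z$ is the least number not in $\operatorname{dom}(p)$.
- If $|t|$ is even, let $E_t=(y_{s(t)},z)$, where $z$ is the least number not in $\operatorname{ran}(p)$.

Call $y_{s(t)}$ the *head* of $E_t$ and $z$ its *tail*. The tail is less than $|t|$, so it is at most $y_{s(t)-1}$. An edge is determined by its head, and no head lies in $S$. As $y_{s(t)}$ exceeds all points occurring in $p$, the set $e_\eta=\{E_t:\emptyset\ne t\subset\eta\}$ is a permutation of $\omega$ for each $\eta\in\omega^\omega$. It depends continuously on $\eta$.

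c. A *word* is an expression

$$u=g_\ell\,e_{\eta_\ell}^{\epsilon_\ell}\,g_{\ell-1}\cdots g_1\,e_{\eta_1}^{\epsilon_1}\,g_0$$

with $\ell\ge0$, $g_i\in S_\infty$ and $\epsilon_i=\pm1$. It is *over $G$* if all $g_i\in G$, and it is *trivial* if $\ell=0$ and $g_0=1$. It is *reduced* if $g_i\ne1$ whenever $\eta_i=\eta_{i+1}$ and $\epsilon_i=-\epsilon_{i+1}$. Thus the reduced words over $G$ are the normal forms of $G*F$.

The *path* of $z$ under $u$ is the sequence of points obtained by applying the letters one at a time. It crosses $\ell$ edges. A *segment* of $u$ is a consecutive part of $u$, with a letter $1$ added at either end if needed.

d. A reduced word is *$n$-regular* if all $g_i\in C_n$, and $s(t)\le n$ whenever $t$ is a common initial segment of two distinct sequences among the $\eta_i$. Segments and inverses of $n$-regular words are $n$-regular. If $Y$ is adapted to $G$, every reduced word over $G$ is $n$-regular for all large $n$.

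**Claim 5:** Let $u$ be $n$-regular and let $u(z)=z'$.

a. Every point on the path of $z$ is at most $y_{\max(n,z,z')}$.

b. If $z'\in S$, then $z'\le y_{\max(n,z)}$.

c. If $z,z'\in S$ and $u$ is not trivial, then $z,z'\le y_n$.

Moreover, if $Y$ is adapted to $G$, then:

d. The natural map $G*F\to S_\infty$ is injective, $u[S]\cap S$ is finite for every $u\in G*F$ other than $1$, and every element of $G*F$ which is not conjugate into $G$ has finitely many fixed points.

**Proof:** Suppose that $\ell\ge1$, and let $y_s$ be the largest head of an edge on the path. We first show:

$(\dagger)$ If $s>n$, then an edge with head $y_s$ can be crossed only as the first edge, with $g_0(z)=y_s$, or as the last edge, with $g_\ell(y_s)=z'$.

Otherwise, a letter $g_i$ with $0<i<\ell$ joins this head to an endpoint $x=g_i^{\pm1}(y_s)$ of a neighbouring edge of the path. By $(*)$, $x>y_{s-1}$. All tails on the path, and all heads other than $y_s$, are at most $y_{s-1}$. So $x=y_s$ is the head of the neighbouring edge too, and $g_i=1$ by $(*)$. Thus a single edge $E_t$ is crossed into its head and then back again, so $\epsilon_i=-\epsilon_{i+1}$. Also $t$ is an initial segment of both $\eta_i$ and $\eta_{i+1}$, and $s(t)>n$, so $\eta_i=\eta_{i+1}$. This is impossible in a reduced word, and $(\dagger)$ is proved.

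a. If $s>n$ and $g_0(z)=y_s$, then $z>y_{s-1}$ by $(*)$, so $s\le z$. Similarly, $g_\ell(y_s)=z'$ gives $s\le z'$. Hence $s\le\max(n,z,z')$. Every point of the path other than $z,z'$ is an endpoint of one of its edges, so (a) follows.

b. Let $m=\max(n,z)$. Since $z'\in S$, the second alternative of $(\dagger)$ is excluded by $(*)$, so $s\le m$. Hence $g_\ell^{-1}(z')\le y_m$, and this also holds when $\ell=0$. By $(*)$, $z'\le y_m$.

c. For $\ell=0$ this is immediate from $(*)$. For $\ell\ge1$, both alternatives of $(\dagger)$ are excluded, so $s\le n$. Then $g_0(z),g_\ell^{-1}(z')\le y_n$, and $(*)$ gives $z,z'\le y_n$.

d. The first two assertions follow from (c). By cyclic reduction, an element which is not conjugate into $G$ is conjugate to a word $u$ with $\ell\ge1$ and $g_\ell=1$, all of whose powers are reduced as written. Choose $n$ such that $u^3$ is $n$-regular. If $u(z)=z$, the path of $z$ under $u^3$ runs three times around the same cycle, so its largest head occurs in the middle copy of $u$. By $(\dagger)$, that head is at most $y_n$. Hence $g_0(z)\le y_n$, which leaves finitely many possibilities for $z$. $\square$

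**Proof of Theorem 2(A):** If $G$ is narrow and cofinitary, then by Claim 5(d) the group $G*F$ is a strictly larger cofinitary group. So an mcg is not narrow. By Claim 3(a), its subgroups of countable index are oligomorphic, and by Claim 3(b) it is not closed. Finally, a $G_\delta$ subgroup of a Polish group is closed [Ke, 9.6]. $\square$

We turn to the construction. From now on, $G$ is a Borel group to which $Y$ is adapted. With part D in mind, we do not assume that $G$ is cofinitary. We identify $M_0=G*F$ with its image in $S_\infty$. This image is Borel, as it is an injective continuous image of the Borel set of reduced words over $G$ [Ke, 15.1].

**Definition 6:** a. Split $S$ into consecutive *blocks* $S_k$ of size $2^{k^2}$, and let $S_{<k}=\bigcup_{j<k}S_j$. A set $Z\subseteq S$ is *null* if $|Z\cap S_k|/|S_k|\to0$. Note that $|S_{<k}|\le 2^{k^2-2k+2}$.

b. A *plan* is a Borel set $\mathcal D$ of pairs $(f,X)$, where $f\in S_\infty$ and $X\subseteq S$ is infinite and null, such that:

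1. If $(f,X)$ and $(f',X')$ are distinct members of $\mathcal D$, only finitely many blocks meet both $X$ and $X'$.
2. If $(f,X)\in\mathcal D$ and $u\in M_0$, then for almost all $k$ the set $uf[X\cap S_k]$ is disjoint from $X\cup S_{<k}$.

c. Given a plan, fix a closed set $K\subseteq\omega^\omega$ and a continuous bijection $\eta\mapsto(f_\eta,X_\eta)$ from $K$ onto $\mathcal D$ [Ke, 13.7]. For $\eta\in K$, let $h_\eta=e_\eta^{-1}f_\eta$. A *site* of $\eta$ is a point $x\in X_\eta$ with $h_\eta(x)\notin X_\eta$. By (2), almost all points of $X_\eta$ are sites.

Let $\pi_\eta$ interchange each site $x$ with $h_\eta(x)$ and fix all other points. These transpositions are disjoint, and $\eta\mapsto\pi_\eta$ is continuous on $K$. For $\eta\notin K$, put $X_\eta=\emptyset$ and $\pi_\eta=1$.

The result of the surgery is $a_\eta=e_\eta\pi_\eta$. It agrees with $f_\eta$ at every site of $\eta$.

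d. For a word $u$, obtain $\dot u$ by replacing each $e_\eta$ by $e_\eta\pi_\eta$ and each $e_\eta^{-1}$ by $\pi_\eta e_\eta^{-1}$. This gives a homomorphism from $M_0$ onto the group $M$ generated by $G$ and the $a_\eta$.

In a path under $\dot u$, a *jump* is a step at which some $\pi_\eta$ moves the current point. It is *outward* if it starts at a site of $\eta$, and *inward* if it ends at one. Before, between and after its jumps, the path follows segments of $u$. In particular, $\dot u(z)=u(z)$ if the path of $z$ has no jump.

A segment between two occurrences $\pi_\eta,\pi_{\eta'}$ contains a letter $e^{\pm1}$, except in the configuration $e_{\eta'}\pi_{\eta'}\,g_i\,\pi_\eta e_\eta^{-1}$. Hence:

$(**)$ If $u$ is reduced and the segment between two occurrences $\pi_\eta,\pi_{\eta'}$ is trivial, then $\eta\ne\eta'$.

**Claim 7:** Let $u$ be a reduced word over $G$. For almost all $k$, the number of $z\in S_k$ whose path under $\dot u$ has a jump is at most

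$$\sum_{i=1}^{\ell}\bigl(|S_{<k}|+2|X_{\eta_i}\cap S_k|\bigr).$$

In particular, $\dot u$ and $u$ agree on $S$ outside a null set.

**Proof:** Suppose that the first jump occurs at $\pi_\eta$, where $\eta=\eta_i$, and let $v\in M_0$ be the segment applied before it.

If the jump is outward, then $v(z)\in X_\eta\subseteq S$. By Claim 5(d), apart from finitely many $z$, this requires $v=1$ and $z\in X_\eta\cap S_k$.

If the jump is inward, then $z=v^{-1}e_\eta^{-1}f_\eta(x)$ for some $x\in X_\eta$. By (2), apart from finitely many $z$, the point $x$ lies in $S_{<k}\cup(X_\eta\cap S_k)$. Since $x$ determines $z$, the bound follows. $\square$

**Claim 8:** If $u\in M_0$ is not conjugate into $G$, then $\dot u$ has finitely many fixed points. Hence $M\cong G*F$, and $M$ is cofinitary if $G$ is.

**Proof:** As in Claim 5(d), we may assume that $\ell\ge1$, that $g_\ell=1$ and that the powers of $u$ are reduced as written. Suppose that $\dot u$ has infinitely many fixed points. Keep infinitely many whose paths jump at the same positions and in the same directions. Different paths have different points at each position, so we may discard the finitely many exceptions whenever we apply (1) or (2). By Claim 5(d) there is at least one jump. We read the jumps cyclically.

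Suppose that an inward jump at $\pi_\eta$ is followed by an outward jump at $\pi_{\eta'}$. The segment of $u^2$ between them maps infinitely many points of $S$ into $S$, so it is trivial by Claim 5(d). Then $X_\eta\cap X_{\eta'}$ is infinite, while $\eta\ne\eta'$ by $(**)$. This contradicts (1).

So all jumps have the same direction. Reading the paths backwards if necessary, we may assume that they are outward. Let $x_j\in X_{\zeta_j}$, for $j\in\mathbb Z/r\mathbb Z$, be the successive sites on one path. Then

$$x_{j+1}=v_jf_{\zeta_j}(x_j),$$

where $\zeta_j$ and $v_j\in M_0$ do not depend on the path. By (2), the block of $x_{j+1}$ is not below the block of $x_j$. So all the $x_j$ lie in one block, and by (1) all the $\zeta_j$ are equal. But then $v_jf_{\zeta_j}(x_j)\in X_{\zeta_j}$, contrary to (2). $\square$

For $f\in S_\infty$, let $D_f$ be the union of the blocks $S_k$ such that $k$ codes a finite initial segment of $f$. This set is not null. For $f\ne f'$, the sets $D_f$ and $D_{f'}$ share only finitely many blocks.

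**Claim 9:** There is a Borel map which assigns to every $f\in S_\infty$ one of the following:

I. an infinite set $X\subseteq D_f$ such that $uf[X]\cap S$ is finite for every $u\in M_0$;

II. an element $u\in M_0$ such that $\{x\in D_f:uf(x)\in S\}$ is not null.

**Proof:** Fix a pruned tree $T$ on $\omega$ and a continuous bijection $p\mapsto u_p$ from $[T]$ onto $M_0$. Let $A_p=u_p^{-1}[S]$. By Claim 5(d), $A_p\cap A_q$ is finite for $p\ne q$. For $\sigma\in T$, let $A_\sigma=\bigcap\{A_p:\sigma\subset p\in[T]\}$. By continuity, $A_p$ is the increasing union of the $A_\sigma$ with $\sigma\subset p$.

Consider the triples $(\sigma,\tau,z)$, where $\sigma,\tau\in T$ are incomparable and $z\in\omega$. Put $(\sigma',\tau',z')\prec(\sigma,\tau,z)$ if $\sigma'\supsetneq\sigma$, $\tau'\supsetneq\tau$, $z'>z$ and $z'\in A_{\sigma'}\cap A_{\tau'}$. An infinite descending sequence would give $p\ne q$ with $A_p\cap A_q$ infinite. So $\prec$ is well-founded. Fix a countable ordinal $\theta$ above all its ranks. It does not depend on $f$.

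Given $f$, call $Z\subseteq\omega$ *positive* if $D_f\cap f^{-1}[Z]$ is not null. The non-positive sets form a proper ideal containing the finite sets. We build a countable family $\mathcal U$ all of whose finite intersections are positive, starting with the single set $f[D_f]$. At stage $\beta\le\theta$, define

$$R_\beta=\{\sigma\in T:Z_{\gamma,\sigma}\in\mathcal U\text{ for all }\gamma<\beta\},\qquad Z_{\beta,\sigma}=\bigcup\{A_{\sigma'}:\sigma\subsetneq\sigma'\in R_\beta\}.$$

Then go through the $\sigma\in T$ in a fixed enumeration. Add $Z_{\beta,\sigma}$ to $\mathcal U$ if all finite intersections remain positive. Otherwise add its complement, which then keeps them positive. This recursion has a fixed countable length and uses only countable quantifiers, so it is Borel in $f$.

We show by induction on $\beta$ that if $\sigma,\tau\in R_\beta$ are incomparable, then every triple $(\sigma,\tau,z)$ has rank at least $\beta$. For $\gamma<\beta$, the set $Z_{\gamma,\sigma}\cap Z_{\gamma,\tau}$ is infinite. A point $z'>z$ in it gives $(\sigma',\tau',z')\prec(\sigma,\tau,z)$ with $\sigma',\tau'\in R_\gamma$. So the rank of $(\sigma,\tau,z)$ exceeds $\gamma$, as required. It follows that $R_\theta$ is a chain.

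**Case 1: Some $Z_{\theta,\sigma}$ is in $\mathcal U$.** Let $p$ be the leftmost branch of $T$ which extends all members of $R_\theta$. Then $A_p\supseteq Z_{\theta,\sigma}$ is positive, so $u_p$ is as in (II).

**Case 2: No $Z_{\theta,\sigma}$ is in $\mathcal U$.** Using a fixed enumeration of the steps of the recursion, choose in a Borel way an infinite $X\subseteq D_f$ such that $f[X]$ is almost contained in each member of $\mathcal U$. Given $p\in[T]$, take the least $\beta$ such that $Z_{\beta,\sigma}\notin\mathcal U$ for some $\sigma\subset p$. All initial segments of $p$ lie in $R_\beta$, so $A_p\subseteq Z_{\beta,\sigma}$. The complement of this set is in $\mathcal U$, so $f[X]\cap A_p$ is finite. Thus $X$ is as in (I). $\square$

**Definition and claim 10:** There is a plan $\mathcal D_0$ such that, for any plan containing it, every $f\in S_\infty$ agrees with some element of $M$ on an infinite set.

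**Proof:** Apply Claim 9 to $f$. In case (II), write $u_f$ for the given element and let $Z_f=\{x\in D_f:u_ff(x)=x\}$. There are three cases.

**Case I.** Thin the given set to an infinite set $X$ with at most one point in each block, and put $(f,X)$ in $\mathcal D_0$. Condition (2) is immediate.

**Case IIA: $Z_f$ is null.** The set of $x\in S$ which $u_ff$ maps into a lower block is null, since it has at most $|S_{<k}|$ points in $S_k$. So there are infinitely many $x\in D_f$ such that $u_ff(x)$ lies in $S\setminus\{x\}$ and not in a lower block than $x$. Choose such points successively, each time taking the least one whose block lies above all previously chosen points and their images under $u_ff$. Let $X$ be the resulting set, and put $(f,X)$ in $\mathcal D_0$.

Condition (2) holds for $u=u_f$ by construction. For $u\ne u_f$, the set $uf[X]\cap S$ is contained in $uu_f^{-1}[S]\cap S$, which is finite.

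**Case IIB: $Z_f$ is not null.** Put nothing in $\mathcal D_0$.

The set $\mathcal D_0$ is Borel. The chosen sets are null, and (1) holds because $X\subseteq D_f$. In Cases I and IIA, $f$ agrees with some $a_\eta$ on an infinite set. In Case IIB, $f$ agrees with $w=u_f^{-1}$ on $Z_f$. By Claim 7, it therefore agrees with $\dot w$ on an infinite subset of $Z_f$. $\square$

**Claim 11:** Suppose that $G\le H\le S_\infty$, that $H$ is $F_\sigma$ and that $Y$ is adapted to $H$. For any plan for $G$, there is a countable family $\mathcal P$ of sets of reduced words over $H$ such that:

a. $\bigcup\mathcal P$ contains every reduced word over $G$ and every word over $H$ with $\ell=0$.

b. The map $u\mapsto\dot u$ is injective on $\bigcup\mathcal P$.

c. Each $P\in\mathcal P$ is a closed subset of some $H^{\ell+1}\times(\omega^\omega)^\ell$, and $u\mapsto\dot u$ maps it homeomorphically onto a closed subset of $\omega^\omega$.

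**Proof:** Write $H$ as an increasing union of sets $L_n\subseteq C_n$ which are closed in $\omega^\omega$. For each $n$, $\ell$ and $(\epsilon_1,\dots,\epsilon_\ell)$, let $P$ be the set of $n$-regular words with these exponents and with all $g_i\in L_n$, such that:

$\alpha$. For each $i$, either $\eta_i\in K$ or $\eta_i\restriction n$ has no extension in $K$.

$\beta$. $X_{\eta_i}\cap X_{\eta_j}\subseteq n$ whenever $\eta_i\ne\eta_j$.

$\gamma$. For every $k\ge n$, at most a third of the points of $S_k$ have a jump on their path under $\dot u$.

Regularity is a closed condition, because distinct $\eta_i$ split before level $n+1$ and $C_n\setminus\{1\}$ is closed. Condition $(\alpha)$ is closed, and under it $X_{\eta_i}$ and $\pi_{\eta_i}$ depend continuously on $\eta_i$. So $P$ is closed and $u\mapsto\dot u$ is continuous on $P$.

Part (a) follows from (1), Claim 7 and the fact that $K$ is closed. For (b), suppose that $\dot u=\dot u'$. By $(\gamma)$, the permutations $u$ and $u'$ agree on an infinite subset of $S$. By Claim 5(d) applied to $H$, the two words are equal.

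For (c), it remains to show that if $u^j\in P$ and $\dot u^j$ converges to $w\in\omega^\omega$, then $(u^j)$ has a convergent subsequence. We pass to subsequences freely.

**Step 1: The $\eta_i^j$ converge.** By $(\gamma)$ and diagonalization, we may assume that for each $k\ge n$ there is $z_k\in S_k$ whose path has no jump for almost all $j$. Its endpoints are eventually $z_k$ and $w(z_k)$. By Claim 5(a) these paths are bounded, so we may assume that the path of each $z_k$ is eventually constant.

Let $E_{t(i,k)}$ be its $i$-th edge. For fixed $i$, the sequences $t(i,k)$ are pairwise distinct, since different starting points give different points at each position. Each of them is an initial segment of $\eta_i^j$ for almost all $j$. So $\eta_i^j$ converges. Hence $e_{\eta_i^j}$ and $\pi_{\eta_i^j}$ converge in $S_\infty$.

**Step 2: For each $z$, the paths of $z$ under the $\dot u^j$ are bounded.** Suppose not. Along a subsequence, the jumps have constant positions and directions, and each point of the path is constant or tends to infinity. The two ends of the path are constant. By Step 1, the two ends of a jump are both constant or both tend to infinity. In the second case we say that the jump *escapes*. If no jump escapes, then Claim 5(a), applied to the segments, bounds the whole path.

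So take a maximal run of consecutive escaping jumps. The segment preceding the run starts at a constant point, so by Claim 5(b) it does not end in $S$ for large $j$. Thus the first jump of the run is inward. Symmetrically, the last one is outward. So the run contains an inward jump followed by an outward one.

For large $j$, the segment between these two jumps is trivial by Claim 5(c). By $(**)$, the two jumps belong to distinct sequences $\eta,\eta'$. But their common site tends to infinity, contrary to $(\beta)$.

**Step 3: The $g_i^j$ converge.** We use induction on $i$. The product of the letters of $\dot u^j$ applied before $g_i^j$ converges to a permutation. So by Step 2, $g_i^j(x)$ is bounded for every $x\in\omega$. A subsequence therefore converges pointwise, and its limit lies in $L_n\subseteq S_\infty$. $\square$

**Proof of Theorem 2(B):** The listed examples are narrow by Claim 3. Choose $Y$ adapted to $G$ and use the plan $\mathcal D_0$. By Claim 8, $M\cong G*F$ is cofinitary. By Claim 10, any element of a cofinitary group containing $M$ agrees infinitely often with an element of $M$, and so belongs to $M$. Thus $M$ is an mcg.

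It is Borel, being an injective Borel image of $M_0$. If $G$ is $F_\sigma$, then Claim 11 with $H=G$ shows that $M$ is $F_\sigma$. $\square$

**Proof of Theorem 2(C):** The excluded classes consist of $G_\delta$ sets, so part A gives one direction.

Let $\Gamma$ be $\mathbf\Sigma^0_\alpha$ with $\alpha\ge2$, or $\mathbf\Pi^0_\alpha$ with $\alpha\ge3$. Let $H=\{\pm1\}^\omega$ act by coordinatewise multiplication on the disjoint union of the sets $\{\pm1\}^n$, which we identify with $\omega$. Then $H$ is a compact cofinitary group, so there is a $Y$ adapted to it. Farah and Solecki [FS] proved that every uncountable Polish group has a $\Gamma$-complete subgroup. Let $G\le H$ be one, and construct the mcg $M$ as in part B.

By Claim 11(a,b), $M\cap H=G$. So $M$ is $\Gamma$-hard.

For the upper bound, let $P_G$ be the set of words in $P\in\mathcal P$ which are over $G$. This is a $\Gamma$ subset of $P$, and $M$ is the union of the images of the sets $P_G$. If $\Gamma=\mathbf\Sigma^0_\alpha$, then $M\in\Gamma$ by Claim 11(c). If $\Gamma=\mathbf\Pi^0_\alpha$, then by Claim 11(b,c), $M$ is obtained from the $F_\sigma$ image of $\bigcup\mathcal P$ by removing the images of the sets $P\setminus P_G$. These are $\mathbf\Sigma^0_\alpha$, so again $M\in\Gamma$. $\square$

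**Proof of Theorem 2(D):** Let $G=\{\pm1\}^\omega$, let $c=(-1,-1,\dots)$, and let $G_{\rm fin}$ be the subgroup of sequences which are eventually $1$. Let $G$ act on the disjoint union of all the sets $\{\pm1\}^n$ and all the quotients $\{\pm1\}^n/\langle c\restriction n\rangle$, which we identify with $\omega$. The only nontrivial element with infinitely many fixed points is $c$. Choose each $y_s$ in an orbit of the first kind which lies entirely above $y_{s-1}$. Then $Y$ is adapted to $G$.

**The plan.** Let $m_k=2^{k^2-k}$, so that $|S_{<k}|=o(m_k)$ and $m_k=o(|S_k|)$. Fix a list $(b_i,z_i)_{i<\omega}$ of $S\times\omega$ in which every pair occurs infinitely often.

Let $f$ fall under Case IIB of Claim 10. Then $|Z_f\cap S_k|\ge2m_k$ for infinitely many $k$. Choose pairwise disjoint infinite sets $J_i$ of such $k$, with $S_k$ above $b_i$ and $z_i$ for all $k\in J_i$. For each $k\in J_i$, choose $m_k$ disjoint pairs $(x,x')$ of points of $Z_f\cap S_k$. Let $\phi_{f,i}$ interchange the members of each of these pairs, interchange $b_i$ and $z_i$, and fix everything else. Let $X_{f,i}$ consist of $b_i$ and the first members of the pairs. All these choices can be made in a Borel way.

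Add all the pairs $(\phi_{f,i},X_{f,i})$ to $\mathcal D_0$. The result is a plan. Indeed, (1) is clear, (2) holds for $u=1$ by construction, and (2) holds for $u\ne1$ by Claim 5(d).

If $\eta\in K$ codes $(\phi_{f,i},X_{f,i})$, then $a_\eta(b_i)=z_i$. To see this, note that $h_\eta(b_i)=e_\eta^{-1}(z_i)$ is either a head or a tail smaller than $z_i$. So it is not in $X_{f,i}\setminus\{b_i\}$. Thus either $b_i$ is a site, or $h_\eta(b_i)=b_i$ and $\pi_\eta$ fixes $b_i$. In both cases $a_\eta(b_i)=z_i$.

**The group.** Let $\rho:M\to G$ be the retraction which sends every $a_\eta$ to $1$. By Claim 8, the nontrivial elements of $M$ with infinitely many fixed points are exactly the conjugates of $c$. As $G$ is abelian, for a subgroup $V\le G$ the group $\rho^{-1}[V]$ is cofinitary iff $c\notin V$.

Let $N=\rho^{-1}[G_{\rm fin}]$. This is a cofinitary normal subgroup of $M$ which contains every $a_\eta$. It is $F_\sigma$ by Claim 11, since $\rho(\dot u)=g_\ell\cdots g_0$ is continuous on each $P\in\mathcal P$ and $G_{\rm fin}$ is countable.

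**Every cofinitary group $N'\supseteq N$ is contained in $M$.** Let $f\in N'$. In Cases I and IIA, $f$ agrees infinitely often with some $a_\eta\in N'$, so $f=a_\eta$.

In Case IIB, let $w=u_f^{-1}$ and $r=\dot w^{-1}f$. Then $r$ fixes every point of $Z_f$ whose path under $\dot w$ has no jump. By Claim 7, $r$ fixes some $b\in S$. Given $z\in\omega$, choose $i$ with $(b_i,z_i)=(b,z)$ such that the code $\eta$ of $(\phi_{f,i},X_{f,i})$ does not occur in $w$. Put $a=a_\eta$.

By (1) and Claim 7, for $k\in J_i$ only $o(m_k)$ points of $S_k$ have a jump under $\dot w$. Hence infinitely many of the chosen pairs $(x,x')$ satisfy $a(x)=x'$, $r(x)=x$ and $r(x')=x'$. For each such pair, $faf^{-1}$ and $\dot wa\dot w^{-1}$ agree at $f(x)$. Both permutations lie in $N'$, so they are equal, which means that $r$ commutes with $a$. Therefore

$$r(z)=ra(b)=ar(b)=a(b)=z.$$

As $z$ was arbitrary, $f=\dot w\in M$.

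**Conclusion.** Let $N'\supseteq N$ be an mcg. Then $\ker\rho\le N'\le M$, so $N'=\rho^{-1}[V]$ for $V=N'\cap G$. By maximality, $V$ is maximal among the subgroups of $G$ which omit $c$. As $G$ is a vector space over $\mathbb F_2$, the subgroup $V$ has index $2$. It is dense, since it contains $G_{\rm fin}$.

If $V$ had the Baire property, then, being nonmeager, it would be clopen by Pettis' theorem [Ke, 9.11], and hence equal to $G$. So $V$ is not Borel, and neither is $N'$. $\square$
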